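\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PB}{\mathcal{P}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Fut}{\mathcal{F}^{\Delta}}
\newcommand{\DF}{\mathbf{DF}}
\newcommand{\Aut}{\mathrm{Aut}}
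\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\dv}{\mathrm{div}}

\title[K-polystability and reductivity]{K-polystable projective bundles with non-reductive automorphism group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in every dimension $n\geq 4$ there is a K-polystable polarized manifold whose automorphism group is not reductive. We also disprove the Codogni--Stoppa conjecture on equivariant K-polystability, and we show that K-stability is not an open condition and that K-polystable degenerations are not unique. Thus four basic theorems on Fano varieties fail for general polarizations.

All the examples are projective bundles over a product of two curves. They come from an effective criterion, which reduces the K-polystability of these bundles, with respect to all normal ample test configurations, to linear algebra.
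\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background}
The oldest obstruction to the existence of a constant scalar curvature K\"ahler (cscK) metric is due to Matsushima and Lichnerowicz \cite{Mat,Lic}: if $c_1(L)$ contains such a metric, then the automorphism group of the polarized manifold $(Y,L)$ is reductive. Donaldson \cite{Don02} conjectured that a cscK metric exists exactly when $(Y,L)$ is K-polystable. Versions of this Yau--Tian--Donaldson correspondence involving stronger stability notions are now theorems \cite{BJ,DZ,Tru}, while the original one was recently disproved by J.~Liu \cite{Liu}.

K-polystability has a second purpose, which is to select the varieties that form a moduli space. For this one expects the following purely algebraic properties.
\begin{enumerate}
\item[(I)] The automorphism group of a K-polystable variety is reductive; see \cite{CD}.
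\item[(II)] K-polystability can be tested on test configurations which are equivariant for any given reductive group of automorphisms \cite[Conjecture 1]{CS}.
\item[(III)] K-stability is a Zariski open condition in families; see \cite{Don15,Oda}.
\item[(IV)] A K-semistable variety has at most one K-polystable degeneration with vanishing Donaldson--Futaki invariant.
\end{enumerate}
For anticanonically polarized Fano varieties these are theorems: see \cite{ABHX} for (I), \cite{Zhu} for (II), \cite{BLX,LXZ} for (III) and \cite{LWX,BX} for (IV). To our knowledge they have remained open for arbitrary polarized manifolds. They are not decided by Liu's example, whose connected automorphism group is $\C^*$ and for which (II) is verified in \cite{Liu}. The main obstacle is that K-polystability is very hard to prove when no cscK metric is available.

\smallskip

Projective bundles $\PP(E)$ are a natural place to look. Over a curve their theory is well developed \cite{ACGT08,ACGT11}. Apostolov and Keller \cite{AK} showed that relative K-polystability forces $E$ to be a direct sum of stable bundles, and Jubert and Yin \cite{JY} reduced the existence of an extremal metric to the weighted uniform stability of a simplex. In this paper we pass to a base of dimension two. A weighted simplex still controls the Donaldson--Futaki invariant, but K-polystability no longer forces $E$ to be a direct sum of stable bundles, and each of (I)--(IV) fails.

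\subsection{Main results and strategy of proof}
Throughout, K-polystability is understood in Donaldson's sense, with respect to all normal ample test configurations of all exponents (Definition \ref{d:kps}). Our first result disproves (I).

\begin{theoremA}\label{t:A}
For every $n\geq 4$ there is a K-polystable polarized manifold $(Y,L)$ of dimension $n$ such that $\Aut^0(Y,L)$ is the group $\C^{n-3}\rtimes \mathrm{GL}_{n-3}(\C)$ of affine transformations of $\C^{n-3}$. In particular, $\Aut^0(Y,L)$ is not reductive.
\end{theoremA}

So K-polystability does not even detect the Matsushima--Lichnerowicz obstruction. Our second result disproves (II), (III) and (IV).

\begin{theoremA}\label{t:B}\leavevmode
\begin{enumerate}
\item There is a polarized manifold $(Y,L)$ of dimension five with $\Aut^0(Y,L)=\C^*$ which is $\C^*$-equivariantly K-polystable, but not K-polystable.
\item There are a polarized manifold $(Y,L)$ of dimension three and an elliptic curve in $\Pic^0(Y)$ such that, for $P$ in this curve, $(Y,L\otimes P)$ is K-stable if and only if $P$ is not a torsion point. Hence K-stability is neither open nor constructible in families, and it is not determined by $c_1(L)$.
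\item There is a K-semistable polarized manifold of dimension four which degenerates, by test configurations with vanishing Donaldson--Futaki invariant, to infinitely many pairwise non-isomorphic K-polystable polarized manifolds.
\end{enumerate}
\end{theoremA}

These statements do not affect the stronger stability notions of \cite{BJ,DZ,Tru}.

\smallskip

Both theorems follow from one criterion. Fix integers $q,r\geq1$. Let $B=C_1\times C_2$, where $C_1$ is an elliptic curve and $C_2$ is a curve of genus $g$. Let $P$ and $\Theta$ be line bundles on $C_1$ of degrees $0$ and $a\geq 1$, and let $H$ be a line bundle on $C_2$ of degree $b\geq1$. We assume that
\begin{equation}\label{genus}
g-1=sb,\qquad\text{where}\quad s:=2q+3+\frac{4q(q+1)}{r+1}.
\end{equation}
Set $M:=P\boxtimes H^2$ and $Q:=(P\otimes\Theta)\boxtimes H$. Given vector spaces $U_0$ and $U_1$ of dimensions $q$ and $r$, an extension
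\begin{equation}\label{ext}
0\longrightarrow M\otimes U_0\longrightarrow E\longrightarrow Q\otimes U_1\longrightarrow 0
\end{equation}
is classified by a linear map
\[
\eta:U_1\longrightarrow U_0\otimes\HH,\qquad \HH:=H^1(C_1,\Theta^{-1})\otimes H^0(C_2,H),
\]
that is, by a representation of a Kronecker quiver. A \emph{subrepresentation} is a pair of subspaces $U_i'\subset U_i$ with $\eta(U_1')\subset U_0'\otimes\HH$. We can evaluate $\eta$ at a point $c\in C_2$, and we call $\eta$ \emph{non-degenerate} if $\ell\circ\eta(c)\neq0$ for all $c\in C_2$ and all non-zero $\ell\in U_0^*$. This is equivalent to the ampleness of $L:=\OO(1)$ on $Y:=\PP(E)$. A $\Z$-filtration of $\eta$ by subrepresentations defines a degeneration of $\PP(E)$ to $\PP(\gr E)$, which we call \emph{linear}.

\begin{theoremA}\label{t:C}
Suppose that $\eta$ is non-degenerate and that $P$ is not torsion. Then $(Y,L)$ is K-semistable. Up to a twist of the polarization by the central fiber, its test configurations with vanishing Donaldson--Futaki invariant are exactly the linear degenerations for which $\gr\,\eta$ is non-degenerate. In particular, $(Y,L)$ is K-polystable if and only if every filtration of $\eta$ with non-degenerate associated graded is split.
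\end{theoremA}

Condition \eqref{genus} gives every linear degeneration the numerical invariant zero. When $\gr\,\eta$ is degenerate, however, the polarization restricts to the non-torsion bundle $P$ on an elliptic curve of the central fiber. As in Zariski's classical example \cite{Zar}, the section ring is then not finitely generated, and there is no test configuration.

The proof that no other test configuration has non-positive invariant has two steps.
\begin{enumerate}
\item We bound the invariant from below by a weighted Futaki functional on a simplex, evaluated on an average of the concave transform of the test configuration. The integrality of the weights gives an additional positive term, unless the concave transform is constant along $B$.
\item When the invariant vanishes, we use multiplier ideals to produce linear forms on the fibers which are adapted to the test configuration. The non-Archimedean Mabuchi functional then shows that there is a single Rees valuation, which is monomial in these forms.
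\end{enumerate}

Several ideas come from earlier work. Concave transforms are due to Witt Nystr\"om \cite{WN} and Boucksom--Chen \cite{BC}, and were applied to K-stability by Sz\'ekelyhidi \cite{Sze}. The closest precedent is \cite{Liu}, where the test configurations with zero invariant of a $\PP^1$-bundle over a product of curves are classified by specializing filtrations and showing that their transforms are affine; the obstruction there is an irrational crease. Hattori \cite{Hat} had earlier separated K-stability from uniform K-stability using strictly log canonical singularities. The function $\Psi$ of Section \ref{s:simplex} is an extremal polynomial in the sense of \cite{ACGT08}, for a class on the boundary of the K\"ahler cone. Our use of Harder--Narasimhan filtrations follows Xiao's method \cite{Xia}, and the second step is inspired by the comparison between the Ding and Mabuchi functionals \cite{Ber,BHJ}.

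\subsection{Organization of the paper}
\begin{itemize}
\item Section \ref{s:review} collects the facts on test configurations and multiplier ideals that we use.
\item Section \ref{s:bundles} describes the bundles, their weighted simplex and their linear degenerations.
\item Section \ref{s:bound} proves the lower bound for the Donaldson--Futaki invariant.
\item Section \ref{s:zero} treats the equality case and proves Theorem \ref{t:C}.
\item Section \ref{s:ex} deduces Theorems \ref{t:A} and \ref{t:B}.
\item Appendix \ref{a:sum} contains an elementary estimate for lattice sums.
\end{itemize}

\section{Review on K-stability and multiplier ideals}\label{s:review}

We work over $\C$, and $\PP(E)$ is the bundle of one-dimensional quotients of $E$. We use both additive and multiplicative notation for line bundles.

\subsection{Test configurations and filtrations}
Our reference is \cite{BHJ}. Let $(Y,L)$ be a polarized manifold of dimension $n$, and put $V:=L^n$ and $R_k:=H^0(Y,kL)$. A \emph{test configuration} $(\Y,\LL)$ consists of a normal variety $\Y$ with a flat projective morphism $\tau:\Y\to\Af^1$, a relatively ample $\Q$-line bundle $\LL$, a compatible $\C^*$-action, and an identification of the fiber over $1$ with $(Y,L)$. It is a \emph{product} if it is the one induced by a one-parameter subgroup of $\Aut(Y,L)$.

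Given a test configuration, the integer $k$ is always taken sufficiently divisible. For $\lambda\in\Z$, let $F^\lambda R_k$ be the space of sections $f$ such that $\tau^{-\lambda}f$ extends to a section of $k\LL$. This is a multiplicative, linearly bounded filtration. Its Rees algebra is finitely generated, and $(\Y,\LL)$ is recovered from it by taking Proj.

We write $w(W)$ for the sum of the jumps of a filtered vector space $W$. Then
\[
\dim R_k=h_0k^n+h_1k^{n-1}+O(k^{n-2}),\qquad w(R_k)=w_0k^{n+1}+w_1k^n+O(k^{n-1}),
\]
and we set
\begin{equation}\label{df}
\bar S:=\frac{2h_1}{h_0},\qquad \mathbf E:=\frac{w_0}{h_0},\qquad \DF(\Y,\LL):=\frac{\bar Sw_0-2w_1}{h_0}.
\end{equation}
Twisting $\LL$ by a rational multiple of the central fiber shifts the filtration and does not change $\DF$.

\begin{define}\label{d:kps}
The pair $(Y,L)$ is \emph{K-semistable} if $\DF\geq0$ for all test configurations. It is \emph{K-polystable} (resp.\ \emph{K-stable}) if moreover equality holds only for products (resp.\ for the trivial test configuration), up to a twist. The equivariant notions are obtained by considering only equivariant test configurations.
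\end{define}

\subsection{The non-Archimedean Mabuchi functional}
The irreducible components of the central fiber define finitely many valuations $v$ of $\C(Y)$, which we call the \emph{Rees valuations}. Each is trivial or divisorial, and it is integer valued if the component is reduced. They come with rational numbers $\varphi(v)$ such that
\begin{equation}\label{rees}
F^\lambda R_k=\{f\in R_k\mid v(f)+k\varphi(v)\geq\lambda\ \text{ for every Rees valuation }v\}.
\end{equation}
The Monge--Amp\`ere measure $\mu$ of the test configuration is a probability measure on the set of Rees valuations, giving positive mass to each of them.

We compute intersection numbers on a model dominating both $Y\times\PP^1$ and the compactification of $\Y$ over $\PP^1$, and we identify divisors on $Y$ with their pull-backs. Let $A_Y$ be the log discrepancy. By \cite[Sections 3, 5 and 7]{BHJ},
\begin{equation}\label{mab}
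\DF(\Y,\LL)\geq\mathbf M:=\int A_Y\,d\mu+V^{-1}(K_Y\cdot\LL^n)+\bar S\,\mathbf E,
\end{equation}
with equality if and only if the central fiber is reduced, and
\begin{equation}\label{energy}
V^{-1}(L\cdot\LL^n)=(n+1)\mathbf E-\int\varphi\,d\mu .
\end{equation}
If $D\subset Y$ is a prime divisor, its pull-back is the sum of its strict transform and a vertical divisor. The strict transform computes the weights of the restricted filtration, so that
\begin{equation}\label{restr}
(D\cdot\LL^n)=n!\lim_{k\to\infty}k^{-n}\,w\big(R_k/H^0(Y,kL-D)\big)+V\int v(D)\,d\mu .
\end{equation}

\subsection{Multiplier ideals}
We use the following facts on the multiplier ideal $\J(D)$ of an effective $\Q$-divisor on a smooth variety $X$; see \cite[Chapter 9]{Laz}.
\begin{enumerate}
\item[(M1)] For every divisorial valuation $v$, we have $v(\J(D))+A_X(v)\geq v(D)$.
\item[(M2)] Let $0<\gamma<1$. If the base ideal of a linear system has order less than $1/\gamma$ at every point, then $\J(\gamma Z)=\OO_X$ for a general member $Z$.
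\item[(M3)] Let $X\to\Af^1$ be smooth and projective, and suppose that the support of $D$ does not contain the fiber $X_0$. Let $\mathcal A$ be a line bundle such that $\mathcal A-K_X-D$ is relatively ample. Then every section of $\mathcal A|_{X_0}\otimes\J(D|_{X_0})$ extends to a section of $\mathcal A\otimes\J(D)$.
\end{enumerate}
The last statement is Nadel vanishing combined with the exact sequence of the restriction theorem.

\section{Projective bundles over a product of curves}\label{s:bundles}

We keep the notation of the introduction. Let $\pi:Y=\PP(E)\to B$ be the projection, and put $N:=q+r$, so that $n=N+1$. We have $R_k=H^0(B,S^kE)$ and
\begin{equation}\label{can}
K_Y=-NL+\pi^*\chi,\qquad\text{where }\chi:=K_B+\det E\text{ is ample.}
\end{equation}

\subsection{Extensions and representations}
The K\"unneth formula gives $\mathrm{Ext}^1(Q,M)=\HH$ and $\Hom(M,Q)=\Hom(Q,M)=0$. Hence morphisms between bundles of the form \eqref{ext} are the same as morphisms of representations. In particular, every subrepresentation defines a subbundle of $E$.

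Since $B$ contains no rational curve, isomorphisms between projective bundles over $B$ send fibers to fibers, and connected linear algebraic groups act trivially on $B$. Therefore, when $L$ is ample,
\begin{equation}\label{aut}
\Aut^0(Y,L)=\Aut(\eta)/\C^*.
\end{equation}

\begin{lemma}\label{l:ample}
The line bundle $L$ is nef. It is ample if $\eta$ is non-degenerate. If $\eta$ is degenerate, then $Y$ contains a curve isomorphic to $C_1$ on which $L$ restricts to $P$.
\end{lemma}

\begin{proof}
The bundle $E\otimes H^{-1}$ is an extension of nef bundles, so $L-H$ and $L$ are nef. If $\ell\circ\eta(c)=0$ with $\ell\neq0$, then $\ell$ extends to a surjection $E|_{C_1\times c}\to P$, which gives the required curve.

Suppose that $E|_{C_1\times c}$ is not ample. Being nef, it has a semistable quotient of degree zero \cite{Har}. As $C_1$ is elliptic, it then has a line bundle quotient $P'$ of degree zero. Since $\Hom(P\otimes\Theta,P')=0$, the map $P\otimes U_0\to P'$ is non-zero. Thus $P'\cong P$, and this map is a non-zero $\ell\in U_0^*$ with $\ell\circ\eta(c)=0$.

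So if $\eta$ is non-degenerate, $L$ is relatively ample over $C_2$. Then $L+jH$ is ample for $j\gg0$, and $L$ is a convex combination of this class and of the nef class $L-H$.
\end{proof}

\subsection{The simplex and its weights}
Choosing bases of $U_0$ and $U_1$, we get a flag of subbundles $0\subset E_1\subset\dots\subset E_N=E$ whose quotients $L_i=E_i/E_{i-1}$ are $M$ for $i\leq q$ and $Q$ for $i>q$. For $m\in\mathbb N^N$ we put
\[
|m|:=\sum_i m_i,\qquad L^m:=\bigotimes_i L_i^{m_i},\qquad V_m:=H^0(B,L^m).
\]
Let $\Delta:=\{x\in\R_{\geq0}^N\mid\sum x_i=1\}$, with the lattice measures $dx$ on $\Delta$ and $d\sigma$ on $\partial\Delta$. Write $u(x):=x_{q+1}+\dots+x_N$. The class $L_x:=\sum x_ic_1(L_i)$ has degree $au$ on $C_1$ and $b(2-u)$ on $C_2$. The weights of our problem are
\[
p(x):=\tfrac12L_x^2=ab\,u(2-u),\qquad \kappa(x):=K_B\cdot L_x=2ab\,s\,u .
\]

Suppose that $P$ is not torsion and that $|m|=k$ is large. Then $L^m$ has no higher cohomology: this is clear if $u(m)\geq1$, and if $u(m)=0$ all the cohomology of $P^k$ vanishes. Hence
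\begin{equation}\label{dim}
\dim V_m=k^2p(m/k)-\tfrac k2\,\kappa(m/k),\qquad \dim R_k=\sum_{|m|=k}\dim V_m .
\end{equation}
Lemma \ref{l:sum} then gives $h_0=\int_\Delta p\,dx$ and $2h_1=\int_{\partial\Delta}p\,d\sigma-\int_\Delta\kappa\,dx$. The weighted Futaki functional of $\Delta$ is
\[
\Fut(f):=\int_{\partial\Delta}fp\,d\sigma-\int_\Delta f\,(\kappa+\bar Sp)\,dx .
\]
By \eqref{df}, $\bar S$ is the unique constant for which $\Fut(1)=0$.

\subsection{Weighted stability of the simplex}\label{s:simplex}
On a standard simplex $\Delta'$ with $d\geq2$ vertices and barycenter $x_0$, the divergence theorem for the vector field $x-x_0$ reads
\begin{equation}\label{div}
\int_{\partial\Delta'}f\,d\sigma-d(d-1)\int_{\Delta'}f\,dx=d\int_{\Delta'}\langle df,x-x_0\rangle\,dx .
\end{equation}
If $f$ is continuous and convex, the right-hand side is at least $d\int(f-f(x_0))\,dx$. By Jensen's inequality it is non-negative, and it vanishes exactly when $f$ is affine.

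\begin{prop}\label{p:simplex}
For every continuous convex function $f$ on $\Delta$ we have $\Fut(f)\geq0$, with equality if and only if $f$ is affine.
\end{prop}

\begin{proof}
Put $p_0:=u(1-u/2)$ and $\varpi:=u^{r-1}(1-u)^{q-1}$. Consider
\[
\Psi(u):=\frac{r-1}{r+1}\,u^{r+1}(1-u)^{q+1}+\frac12\,u^{r+2}(1-u)^q,
\]
which is positive on $(0,1)$. We claim that, for some constant $S$,
\begin{equation}\label{ode}
\frac{\Psi''}{\varpi}=\Big(\frac{r(r-1)}{u}+\frac{q(q-1)}{1-u}\Big)p_0-su-Sp_0 .
\end{equation}
The difference of the two sides is a polynomial of degree at most two which vanishes at $u=0$. Its coefficients of $u(1-u)$ and $u^2$ vanish if and only if
\[
s+S=N^2-r-3q-3,\qquad 2s+S=N^2-r+3q+\frac{4q(q-r)}{r+1}.
\]
These equations are compatible precisely for the value of $s$ in \eqref{genus}, which proves the claim.

Write $x=((1-u)x',ux'')$, where $x'$ and $x''$ lie in the simplices $\Delta'$ and $\Delta''$ with $q$ and $r$ vertices. Then $dx=\varpi\,du\,dx'dx''$. Let $\mathcal F'(f)$ and $\mathcal F''(f)$ denote the left-hand side of \eqref{div} in the variable $x'$ and $x''$ respectively; we set $\mathcal F'=0$ if $q=1$, and $\mathcal F''=0$ if $r=1$. Since $\Psi(0)=\Psi'(0)=\Psi(1)=0$, a continuous convex function $h$ on $[0,1]$ satisfies
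\[
\mathcal F_1(h):=\int_0^1h\Psi''\,du-\Psi'(1)h(1)=\int_{(0,1)}\Psi\,dh'\geq0,
\]
with equality exactly when $h$ is affine. Note that $-\Psi'(1)$ equals $p_0(1)$ if $q=1$, and $0$ otherwise. By \eqref{ode}, the functional $\Fut(f)/2ab$, with $S$ in place of $\bar S$, equals
\[
\int\mathcal F_1(f)\,dx'dx''+\int\frac{\varpi p_0}{1-u}\,\mathcal F'(f)\,du\,dx''+\int\frac{\varpi p_0}{u}\,\mathcal F''(f)\,du\,dx' .
\]
This vanishes on affine functions, so $S=\bar S$. It is non-negative on convex functions. If it vanishes, then $f$ is affine in each of $u$, $x'$ and $x''$ separately. Hence $f=(1-u)f(x',0)+uf(0,x'')$ is affine.
\end{proof}

For $\xi\in\R^N$ we also write $\xi$ for the function $x\mapsto\langle\xi,x\rangle$.

\begin{lemma}\label{l:identity}
For every $\xi\in\R^N$,
\[
\big(N(n+1)-\bar S\big)\int_\Delta\xi p\,dx=h_0\sum_i\xi_i+\int_\Delta\xi\,(\chi\cdot L_x)\,dx .
\]
\end{lemma}

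\begin{proof}
The function $\xi p$ is a homogeneous cubic on $\R^N$, and $\sum_i\partial_ip=\det E\cdot L_x$. By \eqref{div} and Euler's identity,
\[
\int_{\partial\Delta}\xi p\,d\sigma=N(N+2)\int_\Delta\xi p\,dx-h_0\sum_i\xi_i-\int_\Delta\xi\,(\det E\cdot L_x)\,dx .
\]
We substitute this in the equality $\Fut(\xi)=0$.
\end{proof}

\subsection{Linear degenerations}
A decreasing $\Z$-filtration of $E$ by subbundles defines a Rees bundle on $B\times\Af^1$. Its projectivization $\PB\to\Af^1$ is a smooth $\C^*$-equivariant degeneration of $Y$ to $\PP(\gr E)$. The filtration induces one on $S^kE$, and $H^0(\PB,\OO(k))$ is the Rees module of the filtration $H^0(B,F^\lambda S^kE)$ of $R_k$. If the filtration comes from subrepresentations, then $\gr E$ is the bundle associated with $\gr\,\eta$.

\begin{lemma}\label{l:linear}
Suppose that $\eta$ is non-degenerate and that $P$ is not torsion. Consider a filtration of $\eta$ by subrepresentations.
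\begin{enumerate}
\item If $\gr\,\eta$ is non-degenerate, then $(\PB,\OO(1))$ is a test configuration with $\DF=0$.
\item If $\gr\,\eta$ is degenerate, then no Veronese subalgebra of $\bigoplus_kH^0(\PB,\OO(k))$ is finitely generated.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The relative ampleness follows from Lemma \ref{l:ample}. Choose bases of $U_0$ and $U_1$ adapted to the filtration, with weights $\xi_1,\dots,\xi_N$. Then
\[
w(R_k)=\sum_{|m|=k}\langle\xi,m\rangle\dim V_m .
\]
By \eqref{dim} and Lemma \ref{l:sum}, $\DF=-\Fut(\xi)/h_0=0$.

(2) By Lemma \ref{l:ample}, the central fiber contains a curve $\Gamma$ on which $\OO(1)$ is the non-torsion bundle $P$. So the base ideal $\mathfrak b_k$ of $\OO(k)$ vanishes on $\Gamma$ for all $k\geq1$. Finite generation would give $\mathfrak b_{lk}=\mathfrak b_k^l$ for some $k$ and all $l$, so that the order of $\mathfrak b_k$ along $\Gamma$ would be unbounded.

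On the other hand, fix a line bundle $J$ on $B$ such that all the $L^m\otimes J$ are globally generated with vanishing $H^1$. The symmetric powers of the Rees bundle are iterated extensions of the $L^m$, so $\OO(k)\otimes J$ is globally generated on $\PB$ for all $k$. As $L$ is ample on $Y$, some $\OO(k_1)\otimes J^{-1}$ has a non-zero section on $\PB$. This section lies in $\mathfrak b_k$ for all $k\geq k_1$, which is a contradiction.
\end{proof}

\section{A lower bound for the Donaldson--Futaki invariant}\label{s:bound}

In this section and the next, $\eta$ is non-degenerate, $P$ is not torsion, and $(\Y,\LL)$ is an arbitrary test configuration for $(Y,L)$. After a twist we may assume that $F^0R_k=R_k$ for all $k$.

\subsection{Leading terms and the concave transform}
Let $z_1,\dots,z_N$ be a local frame of $E$ adapted to the flag $E_\bullet$. A non-zero section of $S^kE$ is a polynomial in the $z_i$. Its \emph{leading term} is the term $\sigma z^m$ whose exponent $m$ is lexicographically smallest. Both $m$ and $\sigma\in V_m$ are independent of the frame, and leading terms are multiplicative. Since $H^1(B,L^m)=0$, every non-zero element of $V_m$ occurs.

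Let $F^\lambda V_m$ be the subspace of $V_m$ formed by zero and the leading terms of sections in $F^\lambda R_k$. This is a multiplicative filtration of $\bigoplus V_m$, with $F^0V_m=V_m$ and
\[
w(R_k)=\sum_{|m|=k}w(V_m).
\]
Write $L^m=L^m_{(1)}\boxtimes L^m_{(2)}$. The space $F^\lambda V_m$ generates a subsheaf
\[
\W_{m,\lambda}\subset H^0(C_1,L^m_{(1)})\otimes L^m_{(2)}
\]
on $C_2$. Fix a point $c\in C_2$ at which these countably many subsheaves are all subbundles, and fix any point $o\in C_1$.

For $0\neq\sigma\in V_m$, let $y_2$ be the order of $\sigma$ along $C_1\times c$. Its initial coefficient is a section of $L^m_{(1)}$, and we let $y_1$ be the order of this section at $o$. Sending $f\in R_k$ to $\nu(f):=(m,y_1,y_2)$, computed from its leading term, defines the valuation of an admissible flag on $Y$. Its Okounkov body is contained in the polytope
\[
\hat\Delta:=\{(x,y)\mid x\in\Delta,\ 0\leq y_1\leq au(x),\ 0\leq y_2\leq b(2-u(x))\},
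\]
and is equal to it because both have volume $h_0$.

Let $G$ be the smallest upper semicontinuous concave function on $\hat\Delta$ such that
\begin{equation}\label{G}
kG(\nu(f)/k)\geq\lambda\qquad\text{whenever }0\neq f\in F^\lambda R_k .
\end{equation}
It is bounded and non-negative, and it is continuous because $\hat\Delta$ is a polytope. By \cite{BC,WN}, $w_0=\int_{\hat\Delta}G$. Define
\[
\bar G(x):=\int_{[0,1]^2}G\big(x,\ t_1au(x),\ t_2b(2-u(x))\big)\,dt_1dt_2 .
\]
As $u$ is affine, $\bar G$ is continuous and concave on $\Delta$, and $w_0=\int_\Delta\bar Gp\,dx$.

Since $\W_{m,\lambda}$ is a subbundle at $c$, the initial coefficient of a section in $F^\lambda V_m$ lies in the fiber of $\W_{m,\lambda}$ at $c$. It is therefore the restriction to $C_1\times c$ of another section in $F^\lambda V_m$. It follows that
\begin{equation}\label{mono}
G(x,y_1,0)\geq G(x,y_1,y_2).
\end{equation}

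\subsection{Linear systems on the base}
Fix $m$ with $|m|=k$ and $u(m)\geq1$. Put $a_m:=au(m)$ and $b_m:=b(2k-u(m))$, so that $\dim V_m=a_m(b_m-g+1)$. Consider the function
\[
G_m(y):=kG(m/k,y/k)\qquad\text{on }\Box_m:=[0,a_m]\times[0,b_m].
\]
Let $\rho_\lambda(t)$ be the rank of the step of the Harder--Narasimhan filtration of $\W_{m,\lambda}$ with slopes at least $t$. All slopes lie in $[0,b_m]$.

\begin{lemma}\label{l:width}
Let $t\in[0,b_m]$ with $\rho_\lambda(t)\geq1$. Then the interval $I_\lambda(t):=\{y_1\mid G_m(y_1,t)\geq\lambda\}$ is non-empty. If $\rho_\lambda(t)\geq2$, its length is at least $\rho_\lambda(t)$.
\end{lemma}

\begin{proof}
Write $W:=F^\lambda V_m$ and $\W:=\W_{m,\lambda}$. Since $W$ generates $\W$, the module $\bigoplus_lH^0(C_2,S^l\W)$ is finite over the symmetric algebra of $W$. Hence there is $l_0$ such that $H^0(C_2,S^l\W)$ maps into $F^{(l-l_0)\lambda}V_{lm}$ for all $l\geq l_0$.

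Let $\W'\subset\W$ be the step with slopes at least $t$, and let $\Lambda\subset H^0(C_1,L^m_{(1)})$ be its fiber at $c$. Then $\dim\Lambda=\rho_\lambda(t)$. Put $t_l:=\lfloor lt\rfloor-2g$ if $t>0$, and $t_l:=0$ if $t=0$. For large $l$ the bundle $S^l\W'(-t_lc)$ is globally generated, because its slopes are at least $2g$ if $t>0$, while $\W'=\W$ if $t=0$. So every non-zero element of the power $\Lambda^l$ is the initial coefficient, in order $t_l$, of a section in $F^{(l-l_0)\lambda}V_{lm}$. Multiplying by $V_{2m}$, we see that the same holds for
\[
\Lambda^l\cdot H^0(C_1,L^{2m}_{(1)})\qquad\text{and}\qquad F^{(l-l_0)\lambda}V_{(l+2)m}.
\]
Letting $l\to\infty$ in \eqref{G}, we find that $I_\lambda(t)$ is non-empty.

Suppose now that $\dim\Lambda\geq2$, and let $D\subset L^m_{(1)}$ be the line bundle generated by $\Lambda$. Since $C_1$ is elliptic, $\dim\Lambda\leq\deg D\leq a_m$. The base point free pencil trick gives $\Lambda\cdot H^0(J)=H^0(D\otimes J)$ whenever $\deg J>\deg D$. Therefore
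\[
\dim\big(\Lambda^l\cdot H^0(L^{2m}_{(1)})\big)=h^0(D^l\otimes L^{2m}_{(1)})\geq l\rho_\lambda(t).
\]
At least $l\rho_\lambda(t)$ distinct orders of vanishing at $o$ thus occur. In the limit, $I_\lambda(t)$ contains two points at distance at least $\rho_\lambda(t)$.
\end{proof}

We denote by $\{\cdot\}$ the fractional part.

\begin{lemma}\label{l:slice}
Uniformly in $m$ as $k\to\infty$,
\[
w(V_m)\leq k\bar G(m/k)\dim V_m-\int_{\Box_m}\{G_m\}\,dy+o(k^2)+O\big(k^2/u(m)\big).
\]
\end{lemma}

\begin{proof}
A semistable bundle on $C_2$ of rank $\rho$ and slope $t$ has $h^0\leq\rho\,(\max(t-2g,0)+g+1)$. For $t\geq2g$ this is Riemann--Roch, and otherwise we twist by an effective divisor to bring the slope into $(2g-1,2g]$. Consequently,
\begin{equation}\label{HN}
\dim F^\lambda V_m\leq\int_{2g}^{b_m}\rho_\lambda(t)\,dt+(g+1)\rho_\lambda(0).
\end{equation}

Fix $t$, and let $\lambda^*=O(k)$ be the maximum of $G_m(\cdot,t)$. As $G_m$ is concave and non-negative, $I_\lambda(t)$ has length at least $a_m(1-\lambda/\lambda^*)$ for $1\leq\lambda\leq\lambda^*$. So there are only $O(k/u(m))$ integers $\lambda\geq1$ for which $I_\lambda(t)$ is non-empty and of length less than one. For all other $\lambda\geq1$, Lemma \ref{l:width} bounds $\rho_\lambda(t)$ by the length of $I_\lambda(t)$. Hence
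\[
\sum_{\lambda\geq1}\rho_\lambda(t)\leq\int_0^{a_m}\lfloor G_m(y_1,t)\rfloor\,dy_1+O\big(k/u(m)\big).
\]
Put $T:=\int_0^{a_m}G_m(y_1,0)\,dy_1$. Summing \eqref{HN} over $\lambda\geq1$, we obtain
\[
w(V_m)\leq\int_{\Box_m\cap\{y_2\geq2g\}}\lfloor G_m\rfloor\,dy+(g+1)T+O\big(k^2/u(m)\big).
\]
By the uniform continuity of $G$, the integral of $\lfloor G_m\rfloor$ over the strip $\{y_2\leq2g\}$ is $2gT+o(k^2)$. Thus
\[
w(V_m)\leq\int_{\Box_m}\lfloor G_m\rfloor\,dy-(g-1)T+o(k^2)+O\big(k^2/u(m)\big).
\]
Finally, $\int_{\Box_m}G_m=a_mb_m\,k\bar G(m/k)$, and \eqref{mono} gives $T\geq a_m\,k\bar G(m/k)$.
\end{proof}

\subsection{K-semistability}

\begin{prop}\label{p:semi}
We have $\DF(\Y,\LL)\geq0$. If equality holds, then there is $\xi\in\R^N_{\geq0}$ such that all the jumps of $V_m$ are at most $\langle\xi,m\rangle$, and
\begin{equation}\label{defect}
\sum_{|m|=k}\big(\langle\xi,m\rangle\dim V_m-w(V_m)\big)=O(k^{n-1}).
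\end{equation}
In that case $w_0=\int_\Delta\xi p\,dx$.
\end{prop}

\begin{proof}
We sum the estimate of Lemma \ref{l:slice} over $m$, recalling that $V_m=0$ if $u(m)=0$. There are $O(k^{N-2})$ exponents with a given value of $u(m)$, so the error terms add up to $o(k^n)$. Put
\[
\varepsilon:=\liminf_{k\to\infty}k^{-n}\sum_{|m|=k}\int_{\Box_m}\{G_m\}\,dy\ \geq0 .
\]
By \eqref{dim} and Lemma \ref{l:sum}, we have $2w_1\leq\int_{\partial\Delta}\bar Gp\,d\sigma-\int_\Delta\bar G\kappa\,dx-2\varepsilon$. In other words,
\[
h_0\,\DF(\Y,\LL)\geq\Fut(-\bar G)+2\varepsilon .
\]
By Proposition \ref{p:simplex} this is non-negative. If $\DF=0$, then $\bar G$ is affine and $\varepsilon=0$.

We claim that $\varepsilon>0$ unless $G$ is independent of $y$. Indeed, if $G$ depends on $y$, there is an interior point where $G$ is differentiable and $\partial G/\partial y_i\neq0$ for some $i$. By concavity, on a small box around this point $G$ is monotone in $y_i$, with difference quotients bounded in absolute value between two positive constants. Along a segment in the $y_i$-direction of the rescaled box, $G_m$ therefore crosses a number of unit intervals comparable to $k$, and each of them contributes a definite amount to the integral of $\{G_m\}$. Integrating in the other variable and summing over $m$ gives $\varepsilon>0$.

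So if $\DF=0$, then $G(x,y)=\langle\xi,x\rangle$ for some $\xi\in\R_{\geq0}^N$, and the bound on the jumps follows from \eqref{G}. The sum $\sum_m\langle\xi,m\rangle\dim V_m$ has the same leading coefficient $w_0$ as $w(R_k)$. It also has the same second coefficient, because $\Fut(\xi)=0=\DF$. This proves \eqref{defect}.
\end{proof}

\section{Test configurations with vanishing invariant}\label{s:zero}

We now assume that $\DF(\Y,\LL)=0$, and we let $\xi$ be as in Proposition \ref{p:semi}. For a Rees valuation $v$ and a divisor $Z$ on $B$, we define
\begin{align*}
\theta(v)&:=A_Y(v)+N\varphi(v)-\sum_i\xi_i,\\
\delta(Z)&:=V^{-1}(\pi^*Z\cdot\LL^n)-h_0^{-1}\int_\Delta\xi\,(Z\cdot L_x)\,dx .
\end{align*}
The number $\delta(Z)$ depends linearly on the numerical class of $Z$. Combining \eqref{mab}, \eqref{energy}, \eqref{can} and Lemma \ref{l:identity}, we obtain
\begin{equation}\label{split}
0=\DF(\Y,\LL)\geq\mathbf M=\int\theta\,d\mu+\delta(\chi).
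\end{equation}
We will show that both terms on the right are non-negative.

\subsection{Lifting linear forms}
Let $e_1,\dots,e_N$ be the standard basis of $\Z^N$.

\begin{lemma}\label{l:lift}
Let $J$ be a line bundle on $B$ such that $J-\chi$ is ample. Let $\alpha\in\{0,e_1,\dots,e_N\}$ and $0\neq\sigma\in H^0(B,L^\alpha\otimes J)$. Then there is a section $t$ of $S^{|\alpha|}E\otimes J$ with leading term $\sigma z^\alpha$ such that, for every Rees valuation $v$,
\[
v(t)+|\alpha|\varphi(v)+\theta(v)\geq\langle\xi,\alpha\rangle .
\]
\end{lemma}

\begin{proof}
Put $d:=N+|\alpha|$. Fix a rational number $\epsilon\in(0,1)$, take $k$ large, and set $\gamma:=(d-\epsilon)/k$. Consider the exponents $m$ with $|m|=k$ and
\[
\Big|\frac{m_i}k-\frac{1+\alpha_i}d\Big|\leq\frac{\epsilon}{2d^2}\qquad\text{for all }i .
\]
They satisfy $\gamma m_i<1+\alpha_i$, and their number is comparable to $k^{N-1}$. By \eqref{defect}, for one of them $\langle\xi,m\rangle\dim V_m-w(V_m)=O(k)$. Put $\lambda:=\lfloor\langle\xi,m\rangle\rfloor$. Each jump of $V_m$ less than $\lambda$ contributes at least one to this difference, so $F^\lambda V_m$ has codimension $O(k)$ in $V_m$.

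Both degrees of $L^m$ are comparable to $k$, so $V_m$ separates jets of order comparable to $k$ at every point of $B$. It follows that the base ideal of $F^\lambda V_m$ has order $O(\sqrt k)$ at every point. By (M2), the divisor $Z$ of a general element of $F^\lambda V_m$ satisfies $\J(\gamma Z)=\OO_B$. Choose $f\in F^\lambda R_k$ having this element as its leading term.

Pick integers $j_1\gg j_2\gg\dots\gg j_N>0$ so that, in degree $k$, the weight $\langle j,\cdot\rangle$ induces the lexicographic order. Let $\PB\to\Af^1$ be the degeneration given by the flag $E_\bullet$ with these weights. Its central fiber is $Y_0=\PP(\bigoplus L_i)$. The section $\tau^{-\langle j,m\rangle}f$ extends to $\PB$ and restricts on $Y_0$ to the leading term of $f$. Let $\mathcal D$ be $\gamma$ times its divisor. Writing $D_i:=\{z_i=0\}\subset Y_0$, we have
\[
\mathcal D|_{Y_0}=\sum_i\gamma m_iD_i+\gamma\pi^*Z,\qquad
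\J(\mathcal D|_{Y_0})=\OO\Big(-\sum_i\lfloor\gamma m_i\rfloor D_i\Big).
\]
Since $\lfloor\gamma m_i\rfloor\leq\alpha_i$, the section $\sigma z^\alpha$ of $\mathcal A:=\OO(|\alpha|)\otimes J$ on $Y_0$ lies in this ideal. Moreover,
\[
\mathcal A-K_\PB-\mathcal D\equiv\epsilon\,\OO(1)+J-\chi
\]
is relatively ample, because $\bigoplus L_i$ is nef and $J-\chi$ is ample. By (M3), $\sigma z^\alpha$ extends to a section of $\mathcal A\otimes\J(\mathcal D)$, which we may take to be homogeneous for the $\C^*$-action.

The restriction $t$ of this section to $Y$ has leading term $\sigma z^\alpha$ and lies in $\J(\gamma\,\dv f)$. By (M1) and \eqref{rees}, every Rees valuation satisfies
\[
v(t)+A_Y(v)\geq\gamma\,v(f)\geq\gamma\lambda-\gamma k\,\varphi(v).
\]
Let $k\to\infty$ and then $\epsilon\to0$. The right-hand side tends to $\sum_i\xi_i+\langle\xi,\alpha\rangle-d\varphi(v)$. There are finitely many Rees valuations, and each has discrete values. So the limiting inequality holds for $t$ once $\epsilon$ is small and $k$ is large.
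\end{proof}

From now on we fix $J$ as in Lemma \ref{l:lift}, such that $J$ and all the $L_i\otimes J$ are globally generated. Taking $\alpha=0$ and a section $\sigma$ with $v(\sigma)=0$, we get
\begin{equation}\label{theta}
\theta(v)\geq0\qquad\text{for every Rees valuation }v .
\end{equation}

\subsection{The Rees valuations}

\begin{lemma}\label{l:delta}
For every prime divisor $Z\subset B$, we have $\delta(Z)\geq\int v(\pi^*Z)\,d\mu$.
\end{lemma}

\begin{proof}
Let $I_k:=H^0(B,S^kE(-Z))\subset R_k$, with the induced filtration. The leading terms of its elements lie in the spaces $H^0(B,L^m(-Z))$. Since the jumps of $V_m$ are at most $\langle\xi,m\rangle$, and $\xi\geq0$,
\[
w(I_k)\leq\sum_{|m|=k}\langle\xi,m\rangle\,h^0(B,L^m(-Z)).
\]
By Kodaira vanishing and Riemann--Roch, $h^0(L^m(-Z))=\dim V_m-Z\cdot L^m+O(1)$ as soon as $u(m)$ exceeds a constant depending on $Z$. There are $O(k^{q-1})$ remaining exponents, and they contribute an error $O(k^{q+1})=O(k^{n-1})$. Together with \eqref{defect}, this gives
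\[
w(R_k/I_k)=w(R_k)-w(I_k)\geq k^n\int_\Delta\xi\,(Z\cdot L_x)\,dx-o(k^n).
\]
We conclude by \eqref{restr}, since $V=n!\,h_0$.
\end{proof}

\begin{prop}\label{p:rees}
The central fiber of $\Y$ is reduced, and there is a single Rees valuation $v$. It is trivial on $\C(B)$, and it is monomial in a basis $t_1,\dots,t_N$ of the generic fiber of $E$, where $t_i$ has leading exponent $e_i$ and $v(t_i)+\varphi(v)=\xi_i$.
\end{prop}

\begin{proof}
By Lemma \ref{l:delta}, $\delta$ is non-negative on effective divisors, so $\delta(\chi)\geq0$. Hence \eqref{split} and \eqref{theta} show that $\DF=\mathbf M$, that $\delta(\chi)=0$, and that $\theta(v)=0$ for every Rees valuation $v$. The first equality means that the central fiber is reduced.

For any prime divisor $Z\subset B$, the class $l\chi-Z$ is effective for large $l$. Thus $\delta(Z)=0$, and Lemma \ref{l:delta} gives $v(\pi^*Z)=0$. So the center of $v$ dominates $B$, and $v$ is trivial on $\C(B)$.

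Apply Lemma \ref{l:lift} with $\alpha=e_i$ to obtain sections $t_i$, and trivialize $J$ at the generic point of $B$. The $t_i$ form a basis of the generic fiber of $E$. Over a dense open subset of $B$, their divisors are the coordinate hyperplanes of $\PP^{N-1}$, which form a log canonical pair. Therefore
\[
A_Y(v)\geq\sum_iv(t_i)\geq\sum_i\xi_i-N\varphi(v)=A_Y(v).
\]
So $v(t_i)=\xi_i-\varphi(v)$ for all $i$, and $v$ is either trivial or a log canonical place of this simple normal crossing pair. In both cases it is monomial. As the $t_i$ have no common zero on the generic fiber, $\min_iv(t_i)=0$ and $\varphi(v)=\min_i\xi_i$. The $t_i$ do not depend on $v$, so these conditions determine $v$.
\end{proof}

\subsection{Proof of Theorem \ref{t:C}}

\begin{proof}
K-semistability is contained in Proposition \ref{p:semi}, and Lemma \ref{l:linear} shows that the linear degenerations in the statement have vanishing invariant.

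Conversely, suppose that $\DF(\Y,\LL)=0$, and let $v$ be given by Proposition \ref{p:rees}. It is integer valued, so after a twist we may assume that $\xi\in\Z^N$. Let $F^\lambda E\subset E$ be the saturated subsheaf whose generic fiber is
\[
\{t\mid v(t)+\varphi(v)\geq\lambda\}=\mathrm{span}\{t_i\mid\xi_i\geq\lambda\}.
\]
Consider the map $F^\lambda E\cap E_i\to L_i$. If $\xi_i<\lambda$ it is zero, because the basis $(t_i)$ is triangular with respect to $E_\bullet$. If $\xi_i\geq\lambda$, Lemma \ref{l:lift} lifts every section of $L_i\otimes J$ to a section of $(F^\lambda E\cap E_i)\otimes J$, so the map is surjective. It follows that $F^\lambda E$ is a subbundle, and that $E_\bullet$ induces on it a filtration with quotients $L_i$, $\xi_i\geq\lambda$.

In particular, $F^\lambda E\cap(M\otimes U_0)$ is the tensor product of $M$ with a subbundle of the trivial bundle $U_0$ having trivial determinant. Such a subbundle is constant, since the induced map to the Grassmannian is. The same applies to the image of $F^\lambda E$ in $Q\otimes U_1$. Thus $F^\lambda E$ is the subbundle associated with a subrepresentation of $\eta$.

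Since $v$ is monomial, \eqref{rees} gives $F^\lambda R_k=H^0(B,F^\lambda S^kE)$. So the Rees algebra of $(\Y,\LL)$ is a Veronese subalgebra of $\bigoplus_kH^0(\PB,\OO(k))$, where $\PB$ is the linear degeneration defined by $F^\bullet E$. It is finitely generated. By Lemma \ref{l:linear}, $\gr\,\eta$ is non-degenerate, and then $(\Y,\LL)=(\PB,\OO(1))$.

The filtration $F^\bullet E$ is determined by the test configuration. By \eqref{aut}, the products are those for which it comes from a grading of $\eta$, that is, for which it is split. This proves the last assertion.
\end{proof}

\section{Proof of Theorems \ref{t:A} and \ref{t:B}}\label{s:ex}

Given $q$ and $r$, put $b:=2(r+1)$, so that $g:=1+sb$ is an integer. Let $C_2$ be a hyperelliptic curve of genus $g$, and let $H$ be the $(r+1)$-th power of its hyperelliptic line bundle. Choose two sections $\sigma_0,\sigma_1$ of $H$ without common zero. Take $a=4$, let $\epsilon_1,\dots,\epsilon_4$ be a basis of $H^1(C_1,\Theta^{-1})$, and set
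\[
\eta_1:=\epsilon_1\otimes\sigma_0+\epsilon_2\otimes\sigma_1,\qquad
\eta_2:=\epsilon_3\otimes\sigma_0+\epsilon_4\otimes\sigma_1 .
\]
These elements of $\HH$ are linearly independent at every point of $C_2$.

For $0\neq\zeta\in\mathrm{span}(\eta_1,\eta_2)$, let $E_\zeta$ be the extension of $Q$ by $M$ with class $\zeta$. It is ample, and its only non-trivial subrepresentation corresponds to $M$. Hence
\begin{equation}\label{rank2}
\text{every non-trivial filtration of }E_\zeta\text{ has degenerate associated graded.}
\end{equation}
Unless stated otherwise, $P$ is not torsion.

\subsection{Reductivity}

\begin{proof}[Proof of Theorem \ref{t:A}]
Take $q=1$, $r=n-2$ and
\[
E:=E_\zeta\oplus Q^{\oplus(r-1)} .
\]
Thus $U_0=\C$ and $\eta=\ell\otimes\zeta$ for a non-zero linear form $\ell$ on $U_1$, and $\eta$ is non-degenerate. By \eqref{aut}, $\Aut^0(Y,L)$ is the stabilizer of $\ell$ in $\mathrm{GL}(U_1)$. This is the affine group of $\C^{n-3}$.

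Consider a filtration of $\eta$ with non-degenerate associated graded, and let $\lambda_0$ be the jump of $U_0$. For $\lambda>\lambda_0$ we have $F^\lambda U_1\subset\ker\ell$, by the definition of a subrepresentation. Since $\gr\,\eta\neq0$, there is $e\in F^{\lambda_0}U_1$ with $\ell(e)\neq0$. Decompose $\eta$ as the direct sum of $(U_0,\C e)$ and $(0,\ker\ell)$. The step $F^\lambda$ contains the first summand if $\lambda\leq\lambda_0$, and it is contained in the second one if $\lambda>\lambda_0$. Any filtration of the vector space $\ker\ell$ is split, so our filtration is split. By Theorem \ref{t:C}, $(Y,L)$ is K-polystable.
\end{proof}

\subsection{Equivariance}

\begin{proof}[Proof of Theorem \ref{t:B} (1)]
Take $q=r=2$ and $E:=E_{\eta_1}\oplus E_{\eta_2}$. There are bases $f_1,f_2$ of $U_0$ and $f_1',f_2'$ of $U_1$ with $\eta(f_i')=f_i\otimes\eta_i$. The endomorphisms of $\eta$ are diagonal, so $\Aut^0(Y,L)=\C^*$, acting with different weights on the two summands.

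By Theorem \ref{t:C}, $(Y,L)$ is K-semistable, and an equivariant test configuration with vanishing invariant comes from a $\C^*$-invariant filtration with non-degenerate associated graded. Such a filtration is the direct sum of filtrations of $E_{\eta_1}$ and $E_{\eta_2}$, and these are trivial by \eqref{rank2}. So the test configuration is a product, and $(Y,L)$ is equivariantly K-polystable.

Now consider the two-step filtration given by the subrepresentation $(U_0,\C(f_1'+f_2'))$. This subrepresentation is non-degenerate, because $\eta_1(c)$ and $\eta_2(c)$ are independent for all $c$. The quotient corresponds to $Q$, so $\gr\,\eta$ is non-degenerate. The filtration is not split, because $\eta$ is injective while $\gr\,\eta$ is not. By Theorem \ref{t:C}, $(Y,L)$ is not K-polystable.
\end{proof}

\subsection{Openness}

\begin{proof}[Proof of Theorem \ref{t:B} (2)]
Take $q=r=1$ and $E:=E_{\eta_1}$. Varying $P\in\Pic^0(C_1)$ twists $E$ by a line bundle. So $Y$ does not change, and $L$ is twisted by the pull-back of $P$. The group $\Aut^0(Y,L)$ is trivial. If $P$ is not torsion, then $(Y,L)$ is K-stable by \eqref{rank2} and Theorem \ref{t:C}.

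Suppose that $P$ is torsion. Let $\PB$ be the linear degeneration which gives weight $1$ to $M$ and weight $0$ to $Q$. The induced filtration is
\[
F^\lambda R_k=H^0(B,S^{k-\lambda}E\otimes M^\lambda),\qquad 0\leq\lambda\leq k .
\]
Take $k$ large with $P^k$ trivial. Then $M^k$ and $Q^k$ are globally generated. The sections of $M^k$ form $F^kR_k$, and those of $Q^k$ lift to $R_k$ by Serre vanishing on $Y$. We obtain sections of $\OO(k)$ on $\PB$ whose restrictions $\sigma z_1^k$ and $\sigma' z_2^k$ to the central fiber have no common zero. Hence $\OO(1)$ is semiample over $\Af^1$, and its ample model is a non-trivial test configuration with the above filtration.

Its total weight is $w(R_k)=\sum_{\lambda=1}^k\dim F^\lambda R_k$. As $M$ is nef, Fujita vanishing on $Y$ shows that all but a bounded number of these dimensions are Euler characteristics. The others differ from Euler characteristics by $O(k)$. Euler characteristics do not depend on $P$, so the computation of Lemma \ref{l:linear} (1) applies and gives $\DF=0$. Thus $(Y,L)$ is not K-stable.

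Finally, the set of torsion points of an elliptic curve is countably infinite and dense. Its complement is therefore neither open nor constructible.
\end{proof}

\subsection{Uniqueness of polystable degenerations}

\begin{proof}[Proof of Theorem \ref{t:B} (3)]
Take $q=1$ and $r=2$, and let $\eta$ be the inclusion of $U_1:=\mathrm{span}(\eta_1,\eta_2)$ in $\HH$. By Theorem \ref{t:C}, $(Y,L)$ is K-semistable. Each line $\C\zeta\subset U_1$ defines a subrepresentation $(U_0,\C\zeta)$, and hence a test configuration with vanishing invariant and central fiber $\PP(E_\zeta\oplus Q)$. This polarized manifold is K-polystable by the proof of Theorem \ref{t:A}.

An isomorphism between two of these polarized manifolds covers an automorphism $h$ of $B$ with $h^*(E_{\zeta'}\oplus Q)\cong E_\zeta\oplus Q$. Then $h$ preserves the ample line bundle $M\otimes Q^2$. The automorphisms with this property form a finite group, since $B$ contains no rational curve. Moreover, the bundle $E_\zeta\oplus Q$ determines the line $\C\zeta\subset\HH$. So each isomorphism class contains only finitely many of our degenerations.
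\end{proof}

\appendix

\section{Lattice sums of concave functions}\label{a:sum}

The following form of the Euler--Maclaurin formula requires no regularity beyond concavity.

\begin{lemma}\label{l:sum}
Let $h$ be a continuous concave function on $\Delta$, and let $p$ be a polynomial which is non-negative on $\Delta$. Then
\[
\sum_{|m|=k}(hp)(m/k)\leq k^{N-1}\int_\Delta hp\,dx+\frac{k^{N-2}}2\int_{\partial\Delta}hp\,d\sigma+o(k^{N-2}).
\]
If $h$ is affine, the two sides agree up to $O(k^{N-3})$.
\end{lemma}

\begin{proof}
Identify $\Delta$ with $\{0\leq t_1\leq\dots\leq t_{N-1}\leq1\}$. The hyperplanes $kt_i\in\Z$ and $k(t_i-t_j)\in\Z$ define a triangulation of $\R^{N-1}$ which restricts to a triangulation of $\Delta$ with vertices $m/k$. Let $\phi_m$ be the piecewise affine function which equals $1$ at $m/k$ and $0$ at the other vertices. It is symmetric about $m/k$ and has integral $k^{1-N}$. Hence
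\[
k^{N-1}\int_\Delta\phi_mp\,dx=
\begin{cases}
p(m/k)+O(k^{-2})&\text{if }m/k\text{ is an interior point},\\
\frac12p(m/k)+O(k^{-1})&\text{if }m/k\text{ lies on exactly one facet},
\end{cases}
\]
and this quantity is bounded for the $O(k^{N-3})$ remaining vertices. By concavity $\sum_mh(m/k)\phi_m\leq h$ on $\Delta$, with equality if $h$ is affine. Multiplying by $p$ and integrating, we get
\[
\sum_{|m|=k}(hp)(m/k)-\frac12\sum_{m/k\in\partial\Delta}(hp)(m/k)\leq k^{N-1}\int_\Delta hp\,dx+O(k^{N-3}).
\]
The second sum is a Riemann sum on $\partial\Delta$, which concludes the proof.
\end{proof}

\end{document}
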